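\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}\newcommand{\QQ}{\mathbb Q}\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}\newcommand{\EE}{\mathbb E}
\newcommand{\e}{\mathrm e}\newcommand{\ii}{\mathbf i}\newcommand{\eps}{\varepsilon}

\title{Costello's conjecture for quadratic polynomials\\ via lattice point counting}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a quadratic polynomial in $n$ variables that cannot be made reducible by changing fewer than $bn$ coefficients. We prove that $F$ vanishes at a uniformly random point of $\{-1,1\}^n$ with probability at most $b^{-1}\exp(O(\log b/\log\log b))$. This proves the quadratic case of a conjecture of Costello, over every subfield of $\CC$. Over $\RR$ the bound is optimal up to the implied constant. Grebennikov and Kwan had obtained $b^{-1+o(1)}$ for complex polynomials of bounded Chow rank. Without a rank assumption, the best exponent was $13/24$, due to Jin, Kwan, Sauermann and Wang. In higher degrees, we show that the theorem of Grebennikov and Kwan needs no rank assumption on the quadratic terms.
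\end{abstract}

\section{Introduction}

Let $\xi=(\xi_1,\dots,\xi_n)$ be uniformly distributed on $\{-1,1\}^n$. By the Erd\H os--Littlewood--Offord theorem \cite{Erd}, a linear form in $\xi$ with $n$ nonzero coefficients takes each value with probability $O(n^{-1/2})$. Nguyen and Vu conjectured that a multilinear polynomial of degree $d$, with at least $bn^{d-1}$ nonzero coefficients of that degree, takes each value with probability $O_d(b^{-1/2})$. Meka, Nguyen and Vu \cite{MNV} proved this up to logarithmic factors, and Kwan and Sauermann \cite{KS} proved it for $d=2$. The full conjecture is settled in a recent note of Grebennikov \cite{Gre}, who attributes the argument to GPT-6 Pro.

The exponent $1/2$ is attained by polynomials with a linear factor. This paper concerns the better bounds that should hold when there is no approximate factorisation.

\subsection{Quadratic polynomials}

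Let $\FF$ be a subfield of $\CC$. Call a polynomial $F\in\FF[x_1,\dots,x_n]$ of degree $d\ge2$ \emph{$b$-irreducible over $\FF$} if $F-G$ has at least $bn^{d-1}$ nonzero coefficients for every reducible $G\in\FF[x_1,\dots,x_n]$ of degree at most $d$. The zero polynomial counts as reducible. Costello \cite[Conjecture 3]{Cos} predicted that such polynomials satisfy much stronger anticoncentration bounds. His prediction is too strong for $d\ge3$, as shown by Kwan, Sah and Sawhney in an appendix to \cite{JKSW}. The corrected form \cite{GK,JKSW} is
\begin{equation}\label{eq:conj}
\PP[F(\xi)=0]\le O_{d,\eps}(b^{-1+\eps}).
\end{equation}
For $d=2$ and $b=\Omega(n)$ this is Costello's original conjecture.

Costello \cite{Cos} treated bilinear forms. Jin, Kwan, Sauermann and Wang \cite{JKSW} proved three further results for $b=\Omega(n)$. They proved \eqref{eq:conj} for $d$-multilinear forms. They obtained the bound $n^{-13/24+\eps}$ for general quadratics over $\CC$. They also obtained $n^{-1+2/k}$ for quadratics that are far from every form of rank less than $2k^2$.

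At the other extreme, the \emph{Chow rank} of $F$ is the least number of products of $d$ affine-linear polynomials that sum to $F$. Grebennikov and Kwan \cite[Theorem 1.1]{GK} proved two statements for polynomials of bounded Chow rank. The first is the Nguyen--Vu bound, whose rank assumption was removed in \cite{Gre}. The second is \eqref{eq:conj}, for $\FF=\CC$ and $d\ne3$. Our main result removes the rank assumption from this second statement when $d=2$. It also weakens the irreducibility assumption: only \emph{rational} linear factors have to be excluded.

\begin{theorem}\label{thm:main}
Let $b\ge3$ be an integer and let $F\in\CC[x_1,\dots,x_n]$ be quadratic. Suppose that $F-LL'$ has at least $bn$ nonzero coefficients whenever $L$ is a linear form with rational coefficients and $L'$ is a linear form with complex coefficients. Then, for an absolute constant $C$,
\[
\PP[F(\xi)=0]\le\frac1b\exp\Big(\frac{C\log b}{\log\log b}\Big).
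\]
\end{theorem}

\begin{corollary}\label{cor:field}
The same bound holds for every quadratic polynomial that is $b$-irreducible over a subfield $\FF\subseteq\CC$. In particular, \eqref{eq:conj} holds for $d=2$.
\end{corollary}

Example \ref{ex:sharp} shows that Theorem \ref{thm:main}, and Corollary \ref{cor:field} for $\FF\subseteq\RR$, are optimal up to the value of $C$.

\subsection{Polynomials of higher degree}

For larger $d$, our method needs a rank assumption only on the terms of degree at least three. Put $\gamma_d=1$ for $d\ge4$, and $\gamma_3=3/2-1/\sqrt3>0.92$.

\begin{theorem}\label{thm:higher}
Let $d\ge3$. Let $F=F_0+Q\in\CC[x_1,\dots,x_n]$, where $F_0$ has degree $d$ and Chow rank at most $c$, and $Q$ is any polynomial of degree at most $2$. If $F$ is $b$-irreducible over $\CC$ for an integer $b\ge1$, then for every $\eps>0$,
\[
\PP[F(\xi)=0]\le O_{d,c,\eps}(b^{-\gamma_d+\eps}).
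\]
\end{theorem}

Corollary \ref{cor:field} and Theorem \ref{thm:higher} together contain \cite[Theorem 1.1(2)]{GK}. We do not prove \eqref{eq:conj} for arbitrary polynomials of degree $d\ge3$.

\subsection{Organization of the paper}

Section \ref{sec:outline} sketches the argument, and Section \ref{sec:prelim} collects preliminaries. Sections \ref{sec:linear} and \ref{sec:quad} reduce linear and quadratic problems over $\FF_p$ to counting lattice points. Section \ref{sec:complex} transfers this reduction to $\CC$, and Section \ref{sec:proofs} deduces the main results.

\emph{Basic notation.} We write $[n]=\{1,\dots,n\}$. Logarithms are natural unless a base is shown. Implied constants may depend on parameters declared to be fixed. A quantity is \emph{polylogarithmic} if it is at most $(\log n)^{O(1)}$.

\section{Proof outline}\label{sec:outline}

\subsection{Quadratic polynomials}

The difficult polynomials are those of the form ``low rank plus sparse''. A sparse perturbation can have very high rank, so \cite{GK} does not apply. It need not move the polynomial far from low rank, so the high-rank theorem of \cite{JKSW} does not apply either. Deleting variables until the perturbation disappears can cost a power of $n$.

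We first reduce to $n=b$ and pass to a field $\FF_p$ of polynomial size. Call a frequency $\theta\in\FF_p$ \emph{major} if Weyl differencing fails to show that $\EE\exp(2\pi i\theta F/p)$ is negligible. Lemma \ref{lem:structure} writes the coefficient matrix as a matrix of polylogarithmic rank plus a matrix $E$. The typical entry of $\theta E/p$ is within $n^{-1+o(1)}$ of an integer, simultaneously for all major $\theta$. Its closest precedents are Nguyen's quadratic inverse theorem \cite{Ngu} and Davenport's shrinking lemma \cite{Dav}.

\textbf{The dense case.} If $E$ has $n^{2-o(1)}$ nonzero entries, one typical entry confines the major frequencies to a set of density $n^{-1+o(1)}$. This gives the bound directly.

\textbf{The sparse case.} Otherwise, we choose disjoint sets $I_1,\dots,I_r$ of $n^{1-o(1)}$ variables each. Let $D_s$ be a centred version of the contribution of $E$ on $I_s$. The factor $\prod_s(1-\exp(-2\pi i\theta D_s/p))$ is tiny at every major frequency. Expanding it gives, up to a negligible error,
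\[
\PP[F=0]\le\sum_{\emptyset\ne S\subseteq[r]}\PP\Big[F-\sum_{s\in S}D_s=0\Big].
\]
Each polynomial on the right has low rank in the variables of some $I_s$. We can then count lattice points, following the strategy of \cite{GK}. Our rank is unbounded, so we need a version of their reduction that depends polynomially on the dimension (Proposition \ref{prop:linear}).

\subsection{Polynomials of higher degree}

The argument tolerates adding any function of polylogarithmically many linear forms over $\FF_p$. To use this for complex linear forms, we separate them into a part that takes few values and a part that is very spread out (Lemma \ref{lem:fibres}). This step is modelled on \cite[Theorem 7.1]{GK}.

\section{Notation and preliminaries}\label{sec:prelim}

Let $\zeta$ be uniform on $\{0,1\}^n$, so that $2\zeta-(1,\dots,1)$ has the law of $\xi$. The \emph{coefficient matrix} of a polynomial of degree at most $2$ is the symmetric matrix $A$ with zero diagonal in which $A_{ij}$ is the coefficient of $x_ix_j$.

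A \emph{$K$-tuple} is a sequence $\ii=(i_1,\dots,i_K)$ of distinct indices. We write $A[\ii]$ for the corresponding principal submatrix. For $t=(t_1,\dots,t_K)$, we write $t_\ii$ for the vector with $t_j$ in position $i_j$ and zeros elsewhere.

For $u\in\FF_p$, let $\e(u)=\exp(2\pi iu/p)$, and let $\|u\|$ be the distance from $u/p$ to $\ZZ$. Then
\begin{equation}\label{eq:cos}
|\EE\,\e(u\zeta_1)|=\cos(\pi\|u\|)\le\exp(-4\|u\|^2).
\end{equation}
For $v\in\FF_p^n$, put $|v|=(\sum_i\|v_i\|^2)^{1/2}$. This satisfies the triangle inequality.

\subsection{Additive and linear algebra}

A sequence in an abelian group is \emph{dissociated} if its subset sums are distinct. The use of such sequences in Littlewood--Offord theory goes back to Tao and Vu \cite{TV}. The following fact is immediate from the definition.

\begin{fact}\label{fact:diss}
Every term of a sequence $a_1,\dots,a_n$ is a $\{0,\pm1\}$-combination of any maximal dissociated subsequence. If the longest dissociated subsequence has length $D$, then $\sum_i\zeta_ia_i$ takes between $2^D$ and $(2n+1)^D$ values, each with probability at most $2^{-D}$.
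\end{fact}

\begin{fact}[cf.\ {\cite[Lemma 3.5]{GK}}]\label{fact:drop}
From any sequence in $\CC^k$ one can delete at most $k^2s$ terms so that the remaining terms contain $s$ disjoint bases of their span.
\end{fact}
\begin{proof}
While there are fewer than $s$ disjoint bases, delete a maximal family of them. Each round lowers the dimension of the span.
\end{proof}

\begin{fact}[Cramer's rule]\label{fact:cramer}
The kernel of an integer matrix of rank $r$, with entries at most $H$ in absolute value, has a basis of integer vectors with at most $r+1$ nonzero entries, each at most $r!H^r$ in absolute value.
\end{fact}

The next lemma is a standard device from the theory of Freiman isomorphisms; compare \cite{KL}.

\begin{lemma}\label{lem:prime}
Fix $C$, and let $z\in\CC^R$ with $R\le n^C$. Call an integer linear form in $R$ variables \emph{small} if its coefficients are at most $n^C$ in absolute value. Let $\mathcal N$ be a set of at most $n^C$ small forms, none vanishing at $z$. Then there are a prime $n\le p\le n^{O(1)}$ and a vector $\bar z\in\FF_p^R$ such that every small form vanishing at $z$ vanishes at $\bar z$, and no form in $\mathcal N$ vanishes at $\bar z$.
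\end{lemma}
\begin{proof}
Let $V\subseteq\QQ^R$ be the common kernel of the small forms vanishing at $z$. Since $z$ lies in the complex span of $V$, no form in $\mathcal N$ vanishes on all of $V$. Take the basis of $V$ from Fact \ref{fact:cramer}, and combine it with random coefficients from $[|\mathcal N|+1]$. Some such combination $z'$ is a zero of no form in $\mathcal N$. The product of these forms at $z'$ is a nonzero integer of size $\exp(n^{O(1)})$, so it has $n^{O(1)}$ prime factors. Choose another prime $p$ in the required range, and reduce $z'$ modulo $p$.
\end{proof}

\subsection{Number theory}

We use the following dimension growth estimate. It is needed only for Theorem \ref{thm:higher}.

\begin{theorem}[Salberger {\cite[Theorem 0.4]{Sal}}; see also {\cite[Theorem 5]{BCK}}]\label{thm:sal}
Let $K,d\ge3$, and let $\phi\in\ZZ[t_1,\dots,t_K]$ have degree $d$ and top-degree part irreducible over $\CC$. Then for $B\ge1$ and $\eps>0$, the polynomial $\phi$ has $O_{d,K,\eps}(B^{K-2\gamma_d+\eps})$ integer zeros in $[-B,B]^K$.
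\end{theorem}

The next proposition uses standard arguments, including Heath-Brown's bound on the coefficients of a polynomial with many small zeros \cite{HB}.

\begin{proposition}\label{prop:count}
Fix $K$ and $d$. Let $\phi\in\CC[t_1,\dots,t_K]$ have degree $d$ and top-degree part $\tau$. Let $Z$ be its zero set in $[B]^K$, where $B\ge3$.
\begin{enumerate}
\item[(1)] If $d=2$ and $\tau$ has no rational linear factor, then $|Z|\le B^{K-2}\exp(O(\log B/\log\log B))$.
\item[(2)] If $d\ge3$ and $\tau$ is irreducible over $\CC$, then $|Z|\le O_\eps(B^{K-2\gamma_d+\eps})$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\mathcal I$ be the space of rational polynomials of degree at most $d$ that vanish on $Z$. Its complex span contains $\phi$. Hence the greatest common divisor of $\mathcal I$ divides $\phi$, and by the assumption on $\tau$ it has degree $0$ or $d$.

If the degree is $0$, then $\mathcal I$ contains two coprime polynomials. B\'ezout's theorem and the Schwartz--Zippel bound for varieties give $|Z|=O(B^{K-2})$. If the degree is $d$, then $\mathcal I$ is one-dimensional. By Fact \ref{fact:cramer}, we may then rescale $\phi$ to have integer coefficients of size $B^{O(1)}$. Part (2) now follows from Theorem \ref{thm:sal}.

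In (1), $\tau$ is irreducible over $\QQ$, so it has rank at least $2$. After an invertible integer change of variables with bounded entries, $\tau(t_1,t_2,0,\dots,0)$ has nonzero discriminant $\Delta$ and nonzero $t_1^2$ coefficient. The points of $Z$ remain integer points of size $O(B)$. Completing the square twice turns $\phi=0$ into
\[
U^2-\Delta V^2=N(t_3,\dots,t_K).
\]
Here $U,V$ are affine-linear, $\deg N\le2$, and all coefficients are integers of size $B^{O(1)}$. For fixed $t_3,\dots,t_K$, the pair $(U,V)$ determines $(t_1,t_2)$.

Suppose that the value of $N$ is nonzero, and let $\nu$ be its number of positive divisors. If $\Delta$ is a square, factorising gives $O(\nu)$ solutions. Otherwise $U+V\sqrt\Delta$ generates one of at most $\nu$ ideals of norm $|N|$ in the ring of integers of $\QQ(\sqrt\Delta)$. Each such ideal has $O(\log B)$ generators with both conjugates of size $B^{O(1)}$, since a real quadratic fundamental unit is at least $(1+\sqrt5)/2$. The divisor bound $\nu\le\exp(O(\log B/\log\log B))$ therefore handles these slices.

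If the value of $N$ is zero and $\Delta$ is not a square, the slice has at most one solution. If $\Delta$ is a square, then $N$ is not the zero polynomial, since $\tau$ is irreducible over $\QQ$. So it vanishes on $O(B^{K-3})$ slices, each with $O(B)$ solutions.
\end{proof}

\section{Reduction to lattice point counting}\label{sec:linear}

The following proposition plays the role of \cite[Theorem 4.1]{GK}. In place of an inverse theorem, its proof uses Fourier analysis in the style of Hal\'asz \cite{Hal} and the de la Vall\'ee Poussin kernel.

\begin{proposition}\label{prop:linear}
Fix $K$. Let $\Lambda:\FF_p^n\to\FF_p^k$ be linear, let $B\ge4$ be an integer, and let $0<\eta\le1/2$. Put $H=\log_2(p^k/\eta)$. There is a set of at most $H^4B^2$ indices such that, for every $K$-tuple $\ii$ avoiding this set and every $S\subseteq\FF_p^k$,
\[
\PP[\Lambda\zeta\in S]\le\eta+O(B^{-K})\max_{u\in\FF_p^k}\#\{t\in[B]^K:u+\Lambda t_\ii\in S\}.
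\]
\end{proposition}
\begin{proof}
Let $a_1,\dots,a_n$ be the columns of $\Lambda$, and let $\Xi$ be the set of $\psi\in\FF_p^k$ with $\sum_i\|\psi\cdot a_i\|^2\le H$. A maximal dissociated subset $\Xi_0\subseteq\Xi$ has at most $H$ elements. Exclude the indices $i$ with $\|\psi\cdot a_i\|>1/(HB)$ for some $\psi\in\Xi_0$. There are at most $H^4B^2$ of them. By Fact \ref{fact:diss}, every other index satisfies $\|\psi\cdot a_i\|\le1/B$ for all $\psi\in\Xi$.

Let $\chi:\RR/\ZZ\to[0,1]$ equal $1$ within distance $1/B$ of zero, vanish beyond distance $2/B$, and be linear in between. Its Fourier coefficients satisfy $|\nu(t)|\le\min(3/B,B/t^2)$. Write $1_S(u)=\sum_\psi c_\psi\e(\psi\cdot u)$, where $|c_\psi|\le1$. Then
\[
\PP[\Lambda\zeta\in S]-\sum_{t\in\ZZ^K}\prod_{j=1}^K\nu(t_j)\,\PP[\Lambda\zeta+\Lambda t_\ii\in S]
=\sum_\psi c_\psi\,\EE\,\e(\psi\cdot\Lambda\zeta)\Big(1-\prod_{j=1}^K\chi(\psi\cdot a_{i_j}/p)\Big).
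\]
The terms with $\psi\in\Xi$ vanish. By \eqref{eq:cos}, the others total at most $p^ke^{-4H}\le\eta$ in absolute value. Finally, partition $\ZZ^K$ into translates of $[B]^K$. The maxima of $\prod_j|\nu(t_j)|$ on these translates sum to $O(B^{-K})$, which gives the bound.
\end{proof}

\section{Removing the high-rank part}\label{sec:quad}

This section contains the main argument. In this section and the next, $n$ is sufficiently large in terms of the fixed parameters, and
\[
w=\exp(\sqrt{\log n}),\qquad B=\lfloor\sqrt n/w^4\rfloor.
\]
Note that $w=n^{o(1)}$, while every polylogarithmic quantity is $w^{o(1)}$.

\begin{theorem}\label{thm:modp}
Fix $K\ge2$ and $C,\delta>0$. Let $p\ge n$ be prime, and suppose that $k,\log p\le(\log n)^C$. Let $Q\in\FF_p[x_1,\dots,x_n]$ have degree at most $2$ and coefficient matrix $A$. Let $\Lambda:\FF_p^n\to\FF_p^k$ be linear, let $Y\subseteq\FF_p^k$, and let $g:Y\to\FF_p$ be any function. Let $\mathcal T$ be a set of at least $\delta n^K$ $K$-tuples.

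Then there are $\ii\in\mathcal T$, $u\in\FF_p^k$, and a polynomial $q\in\FF_p[t_1,\dots,t_K]$ of degree at most $2$ with coefficient matrix $A[\ii]$, such that
\[
\PP[\Lambda\zeta\in Y,\ Q(\zeta)=g(\Lambda\zeta)]\le\frac{w^6}n+\frac{w^2}{B^K}\#\{t\in[B]^K:u+\Lambda t_\ii\in Y,\ q(t)=g(u+\Lambda t_\ii)\}.
\]
\end{theorem}

We work in this setting for the rest of the section. Put $h=2k\log p+6\log n$, which is polylogarithmic. Let $J\subseteq[n]$ contain each index independently with probability $1/(2w)$. Obtain $\zeta'$ from $\zeta$ by resampling the coordinates in $J$, and put $y=\zeta-\zeta'$. The coordinates of $y$ are independent, and take each of the values $\pm1$ with probability $1/(8w)$.

For $\theta\in\FF_p$, let $\mathcal E_\theta$ be the event that at most $3n/w$ indices $i$ satisfy $\|\theta(Ay)_i\|>w/\sqrt n$. Define the set of \emph{major} frequencies
\[
\Theta=\{\theta\in\FF_p:\PP[\mathcal E_\theta]\ge e^{-h}\}.
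\]
The other frequencies remain negligible even if we alter $Q$ on a small set of variables.

\begin{lemma}\label{lem:minor}
Let $I\subseteq[n]$ with $|I|\le n/w$. Let $Q'$ have degree at most $2$, with coefficient matrix equal to $A$ outside $I\times I$. Then for $\theta\notin\Theta$ and every $\Psi:\FF_p^k\to\CC$ with $|\Psi|\le1$,
\[
|\EE\,\Psi(\Lambda\zeta)\e(\theta Q'(\zeta))|\le n^{-2}.
\]
\end{lemma}
\begin{proof}
Fix $J$. By Cauchy--Schwarz,
\[
|\EE\,\e(\theta Q'(\zeta))|^2\le\EE\,\e\big(\theta(Q'(\zeta)-Q'(\zeta'))\big).
\]
Given the coordinates of $\zeta,\zeta'$ in $J$, this difference is affine-linear in the other coordinates. For $i\notin I\cup J$, the coefficient of $\zeta_i$ is $(Ay)_i$. Apply \eqref{eq:cos} and average over $J$ to get
\[
|\EE\,\e(\theta Q'(\zeta))|^2\le\EE\exp\Big(-4\sum_{i\notin I\cup J}\|\theta(Ay)_i\|^2\Big).
\]
If $|J|\le n/w$ and $\mathcal E_\theta$ fails, the sum is at least $(n/w)(w^2/n)=w$. By the Chernoff bound, the right side is therefore at most $e^{-n/(6w)}+e^{-h}+e^{-4w}\le3e^{-h}$.

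This estimate still holds after adding a linear form to $Q'$. Since $0\in\Theta$, we have $\theta\ne0$. Expanding $\Psi$ in characters thus bounds the required expectation by $p^k\sqrt3\,e^{-h/2}\le n^{-2}$.
\end{proof}

\begin{lemma}\label{lem:structure}
There are a set $U\subseteq[n]$ with $|U|=n-o(n)$, a matrix $E\in\FF_p^{U\times U}$, and real numbers $\mu_{ij}\ge0$ for $i,j\in U$, with the following properties.
\begin{enumerate}
\item[(1)] The matrix $R=E-A[U,U]$ has rank at most $m$, for some polylogarithmic $m$.
\item[(2)] We have $\sum_i\mu_{ij}\le w^3$ for every $j$, and $\mu_{ij}=0$ whenever $E_{ij}=0$.
\item[(3)] If $\mu_{ij}<1/16$, then $\|\theta E_{ij}\|^2\le w^4\mu_{ij}/n$ for every $\theta\in\Theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Theta_0$ be a maximal dissociated subset of $\Theta$, so $|\Theta_0|\le\log_2p$. Let $m$ be the least integer with
\[
2^m>(4e^h)^{(\log_2p)(\log_2n)};
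\]
it is polylogarithmic. Let $T$ be the largest power of two not exceeding $\sqrt n/(10mw)$. Let $\mathcal S$ be the list of elements $2^s\theta$ with $\theta\in\Theta_0$ and $1\le2^s\le T$. It has at most $(\log_2p)(\log_2n)$ members.

Call an index $j$ \emph{good} if
\[
\PP\big[\|\theta(Ay)_j\|>w/\sqrt n\ \big|\ \mathcal E_\theta\big]\le\frac1{2m}\qquad\text{for all }\theta\in\Theta_0.
\]
By the definition of $\mathcal E_\theta$, all but $6m|\Theta_0|n/w=o(n)$ indices are good. Call a nonzero vector $v\in\{0,\pm1\}^n$ \emph{null} if $|\sigma Av|\le2w$ for all $\sigma\in\mathcal S$.

\emph{Claim. Every set $W$ of $m$ good indices supports a null vector.}

Fix $\sigma=2^s\theta\in\mathcal S$. Let $\mathcal V\subseteq\{0,1\}^W$ be a maximal family with $|\sigma A(v-v')|>w$ for all distinct $v,v'\in\mathcal V$. We estimate
\[
\Sigma=\EE\bigg|\frac1{|\mathcal V|}\sum_{v\in\mathcal V}\e(\sigma v^{\mathsf T}Ay)\bigg|^2
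\]
in two ways.

Since the indices in $W$ are good, with probability at least $e^{-h}/2$ we have $\|\theta(Ay)_j\|\le w/\sqrt n$ for all $j\in W$. On this event $\|\sigma v^{\mathsf T}Ay\|\le Tmw/\sqrt n\le1/10$ for all $v\in\mathcal V$, so every summand has real part at least $0.8$. Hence $\Sigma\ge0.32e^{-h}$.

On the other hand, for $a\in\FF_p$,
\[
0\le\EE\,\e(ay_i)=1-\frac{\sin^2(\pi\|a\|)}{2w}\le\exp(-2\|a\|^2/w).
\]
Expanding the square and using the symmetry of $A$ gives $\Sigma\le1/|\mathcal V|+e^{-2w}$. Since $h=o(w)$, the two estimates imply $|\mathcal V|\le4e^h$.

Colour each $v\in\{0,1\}^W$ by some $v'\in\mathcal V$ with $|\sigma A(v-v')|\le w$. Doing this for every $\sigma\in\mathcal S$ produces fewer than $2^m$ combinations of colours. Two distinct vectors receive the same combination, and their difference is null. This proves the claim.

Let $W_0$ be a maximal set of good indices that supports no null vector, so $|W_0|<m$. Let $U$ consist of the other good indices. For each $j\in U$, there is a null vector $v_j$ supported on $W_0\cup\{j\}$ whose $j$th coordinate is $1$. Define
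\[
E_{ij}=(Av_j)_i,\qquad\mu_{ij}=\sum_{\sigma\in\mathcal S}\|\sigma E_{ij}\|^2.
\]
Then $R_{ij}=\sum_{c\in W_0}A_{ic}(v_j)_c$, which gives (1). Also $\sum_i\mu_{ij}\le4w^2|\mathcal S|\le w^3$, which gives (2).

For (3), suppose that $\mu_{ij}<1/16$ and let $\theta\in\Theta_0$. Then $\|2^s\theta E_{ij}\|<1/4$ whenever $1\le2^s\le T$, so each doubling exactly doubles this norm. Thus $\|\theta E_{ij}\|=\|T\theta E_{ij}\|/T\le\sqrt{\mu_{ij}}/T$. By Fact \ref{fact:diss}, every $\theta\in\Theta$ satisfies
\[
\|\theta E_{ij}\|\le(\log_2p)\sqrt{\mu_{ij}}/T\le w^2\sqrt{\mu_{ij}/n}.\qedhere
\]
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:modp}}]
Let $\Psi_\theta(z)=\e(-\theta g(z))$ for $z\in Y$, and $\Psi_\theta(z)=0$ otherwise. The probability to be bounded is
\[
\rho=\frac1p\sum_{\theta\in\FF_p}\EE\,\Psi_\theta(\Lambda\zeta)\e(\theta Q(\zeta)).
\]
Take $U,E,R,m$ and $\mu$ from Lemma \ref{lem:structure}.

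Suppose first that $E$ has at least $n^2/w^2$ nonzero entries. By (2), one of them has $\mu_{ij}\le w^5/n$. By (3), it satisfies $\|\theta E_{ij}\|\le w^5/n$ for all $\theta\in\Theta$. Multiplication by $E_{ij}$ permutes $\FF_p$, so $|\Theta|\le2pw^5/n+1$. Lemma \ref{lem:minor} gives $\rho\le|\Theta|/p+n^{-2}\le w^6/n$, and we are done. Assume from now on that $E$ has fewer than $n^2/w^2$ nonzero entries.

\emph{Step 1: making $E$ symmetric.} The matrix $E-E^{\mathsf T}=R-R^{\mathsf T}$ has rank at most $2m$ and fewer than $2n^2/w^2$ nonzero entries. At most $2n/w$ of its rows have more than $n/w$ nonzero entries. Among the other rows, choose a basis of their span. The supports of these basis rows cover at most $2mn/w$ columns. Delete from $U$ the indices of the former rows and of these columns. We still have $|U|=n-o(n)$, and now $E$ and $R$ are symmetric.

\emph{Step 2: choosing the sets $I_s$.} At least $\delta n^K/2$ tuples in $\mathcal T$ lie in $U$ and have $E_{ij}=0$ for all distinct members $i,j$. Greedily choose at least $\delta n/(2K^2)$ disjoint ones. Keep each of them independently with probability $w^{-4}$. Then discard every kept tuple that has a member $j$ for which the sum of $\mu_{ij}$ over kept indices $i\ne j$ is at least $1/16$.

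By (2) and Markov's inequality, a kept tuple is discarded with probability at most $16K/w$. So in some outcome at least $\delta n/(4K^2w^4)$ tuples survive. Put
\[
r=\lceil\sqrt{\log n}\rceil,\qquad M=\lceil n/w^7\rceil.
\]
Form disjoint sets $I_1,\dots,I_r$, each a union of $M$ surviving tuples. Their union $I$ has size at most $n/w$. By (3),
\begin{equation}\label{eq:HS}
\sum_{i,j\in I_s,\ i<j}\|\theta E_{ij}\|^2\le\frac{w^4}n\cdot\frac{KM}{16}\le Kw^{-3}\qquad(\theta\in\Theta,\ s\in[r]).
\end{equation}

\emph{Step 3: subtracting $E$.} Let $\zeta^*$ be an independent copy of $\zeta$, and put
\[
D_s=\sum_{i,j\in I_s,\ i<j}E_{ij}(\zeta_i-\zeta^*_i)(\zeta_j-\zeta^*_j).
\]
For $S\subseteq[r]$, let $\rho_S$ be the probability that $\Lambda\zeta\in Y$ and $Q(\zeta)-\sum_{s\in S}D_s=g(\Lambda\zeta)$. Then $\rho_\emptyset=\rho$, and
\begin{equation}\label{eq:alt}
\sum_{S\subseteq[r]}(-1)^{|S|}\rho_S=\frac1p\sum_{\theta\in\FF_p}\EE\Big[\Psi_\theta(\Lambda\zeta)\e(\theta Q(\zeta))\prod_{s=1}^r\big(1-\e(-\theta D_s)\big)\Big].
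\end{equation}
For $\theta\notin\Theta$, expand the product, condition on $\zeta^*$, and apply Lemma \ref{lem:minor}. The expectation is at most $2^rn^{-2}\le1/n$ in absolute value.

For $\theta\in\Theta$, replace each $\theta E_{ij}/p$ by its real representative modulo $1$ in $[-1/2,1/2]$. The random variables $(\zeta_i-\zeta_i^*)(\zeta_j-\zeta_j^*)$, for $i<j$, are orthogonal and bounded by $1$. Hence \eqref{eq:HS} gives
\[
\EE|1-\e(-\theta D_s)|\le2\pi\sqrt{Kw^{-3}}\le1/w.
\]
The $D_s$ are independent, so the expectation in \eqref{eq:alt} is at most $w^{-r}\le1/n$ in absolute value.

Thus the left side of \eqref{eq:alt} is at most $1/n$. Since $2^r\le w$, some nonempty $S$ satisfies
\begin{equation}\label{eq:rhoS}
\rho\le w\rho_S+1/n.
\end{equation}

\emph{Step 4: counting lattice points.} Choose $s\in S$. Fix $\zeta^*$ and the coordinates of $\zeta$ outside $I_s$ so that the conditional probability of the event defining $\rho_S$ is at least $\rho_S$. As a function of the remaining coordinates $x\in\{0,1\}^{I_s}$, the quantity $Q(\zeta)-\sum_{s'\in S}D_{s'}$ has the form
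\[
\widetilde Q(x)=-\tfrac12x^{\mathsf T}R[I_s,I_s]\,x+(\text{an affine-linear polynomial}).
\]
Here we used the symmetry of $R$ and the identity $x_i^2=x_i$.

Regard $\widetilde Q$ as a polynomial. It is a quadratic polynomial in at most $m+1$ linear forms. Append these forms to $\Lambda$ to obtain a linear map $\Lambda'$ on $\FF_p^{I_s}$. Then $\widetilde Q=\widetilde q\circ\Lambda'$ with $\deg\widetilde q\le2$, and our event depends only on $\Lambda'x$.

Apply Proposition \ref{prop:linear} to $\Lambda'$ with $\eta=1/n$. Its parameter $H$ is polylogarithmic, so it excludes at most $H^4n/w^8<M$ indices. Some tuple $\ii$ among the $M$ that form $I_s$ avoids them all. We obtain a vector $u'$ and a corresponding $u\in\FF_p^k$ such that, with $q(t)=\widetilde q(u'+\Lambda't_\ii)$,
\[
\rho_S\le\frac1n+O(B^{-K})\,\#\{t\in[B]^K:u+\Lambda t_\ii\in Y,\ q(t)=g(u+\Lambda t_\ii)\}.
\]
The quadratic part of $q$ is $-\frac12t^{\mathsf T}R[\ii]\,t$. Since $E[\ii]$ vanishes off the diagonal, the coefficient matrix of $q$ is $A[\ii]$. Substituting into \eqref{eq:rhoS} proves the theorem.
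\end{proof}

\section{Passing to complex coefficients}\label{sec:complex}

Fix $d\ge2$ and $k\ge0$. In this section,
\begin{equation}\label{eq:form}
F(x)=f(x_1a_1+\dots+x_na_n)+Q(x),
\end{equation}
where $a_1,\dots,a_n\in\CC^k$, and $f,Q$ are complex polynomials of degrees at most $d$ and $2$ respectively.

\begin{theorem}\label{thm:general}
Fix $K\ge2$ and $\delta>0$, and let $\mathcal T$ be a set of at least $\delta n^K$ $K$-tuples. Then there are $\ii\in\mathcal T$ and $\phi\in\CC[t_1,\dots,t_K]$ of degree at most $d$ such that
\[
\PP[F(\zeta)=0]\le\frac{w^7}n+\frac{w^2}{B^K}\#\{t\in[B]^K:\phi(t)=0\}.
\]
Moreover, $\phi(t)$ and $F(t_\ii)$ have the same coefficients in degree $d$, except possibly those of $t_1^2,\dots,t_K^2$ when $d=2$.
\end{theorem}

We first prove a decomposition lemma. For Theorem \ref{thm:main} it is needed only with $f=0$, where it is trivial with $D=0$.

\begin{lemma}\label{lem:fibres}
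There are linear forms $N=(N_1,\dots,N_D)$ with coefficients in $\{0,\pm1\}$, with $D$ polylogarithmic, a quadratic form $Q_0$, and polynomials $P_\alpha(x)$ of degree at most $d-|\alpha|$, indexed by $\alpha\in\ZZ_{\ge0}^D$ with $|\alpha|\le d$, with the following properties. Writing $F_\ell=\sum_\alpha\ell^\alpha P_\alpha$, we have $F(x)=F_{N(x)}(x)$ identically, and
\[
\PP\big[F(\zeta)=0\text{ and }\deg(F_{N(\zeta)}-Q_0)\ge2\big]\le1/n.
\]
\end{lemma}
\begin{proof}
For a subspace $V\subseteq\CC^k$, let $D(V)$ be the length of the longest subsequence of the $a_i$ that is dissociated modulo $V$. Start with $V=\CC^k$. Whenever some $V'\subsetneq V$ has $D(V')\le(D(V)+\log n)^6$, replace $V$ by $V'$. This stops within $k$ steps, so the final value $D=D(V)$ is polylogarithmic. Put $\lambda=D+\log n$.

Let $c_1,\dots,c_D$ be a longest subsequence that is dissociated modulo $V$. By Fact \ref{fact:diss},
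\[
\sum_ix_ia_i=\sum_{j=1}^DN_j(x)c_j+X(x),\qquad X(x)=\sum_ix_ia_i',
\]
where $a_i'\in V$ and the $N_j$ have coefficients in $\{0,\pm1\}$. Modulo any $V'\subsetneq V$, the left side takes at least $2^{\lambda^6}$ values on $\{0,1\}^n$, while $N$ takes at most $(2n+1)^D$. Fact \ref{fact:diss} therefore gives:
\begin{equation}\label{eq:spread}
\text{modulo each }V'\subsetneq V\text{, the }a_i'\text{ have a dissociated subsequence of length at least }\lambda^4.
\end{equation}

Define the $P_\alpha$ by expanding $F_\ell(x)=f(\sum_j\ell_jc_j+X(x))+Q(x)$ in powers of $\ell$. Put $\kappa=n^{-1}(2n+1)^{-D}=2^{-O(\lambda^2)}$, and call $\ell$ \emph{popular} if $\PP[F_\ell(\zeta)=0]\ge\kappa$. The probability that $F(\zeta)=0$ and $N(\zeta)$ is unpopular is at most $1/n$. It remains to show that the popular $F_\ell$ have degree at most $2$ and share the same quadratic part, which we then call $Q_0$.

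Put $m=\lceil\lambda^3\rceil$. For a nonzero form $\beta$ on $V$ of positive degree, let $V_\beta=\{v\in V:\partial_v\beta=0\}$. This is a proper subspace of $V$. For a polynomial $G$ and $z\in\{0,1\}^W$, let $G_z$ be the result of substituting $z$ for the variables in $W$. We use the decoupling inequality from \cite{CTV}, a consequence of Cauchy--Schwarz:
\begin{equation}\label{eq:dec}
\PP[G(\zeta)=0]^2\le\EE_{z,z'}\,\PP[G_z(\zeta)=G_{z'}(\zeta)],
\end{equation}
where $z,z'$ are independent and uniform on $\{0,1\}^W$.

\emph{The degree is at most $2$.} For $0\le s\le d$, consider polynomials $G$ of degree at most $s$ in all but at most $(d-s)m$ of the variables. Require the degree-$s$ part of $G$ to be $\beta(X)$, with the omitted variables set to zero, for some nonzero form $\beta$ of degree $s$ on $V$. Let $\rho_s$ be the supremum of $\PP[G(\zeta)=0]$ over these $G$. Then $\rho_0=0$.

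For $s\ge1$, use \eqref{eq:spread} to choose a set $W$ of $m$ available indices whose $a_i'$ are dissociated modulo $V_\beta$. If $z\ne z'$, then $v=X(z-z')\notin V_\beta$. Also $G_z-G_{z'}$ has degree at most $s-1$, and its part of that degree is $(\partial_v\beta)(X)$. So \eqref{eq:dec} gives $\rho_s^2\le2^{-m}+\rho_{s-1}$. By induction $\rho_s\le2\cdot2^{-m/2^s}<\kappa$.

If $f(\sum_j\ell_jc_j+\cdot)$ has degree $s\ge3$ on $V$, this bound applies to $F_\ell$. Hence that degree is at most $2$ for every popular $\ell$.

\emph{The quadratic parts agree.} Suppose that $G=F_\ell$ and $G'=F_{\ell'}$ are popular and have different quadratic parts. These differ by $\beta(X)$ for a nonzero quadratic form $\beta$ on $V$. Choose $W$ of size $m$ as above.

By \eqref{eq:dec}, there are $z_0$ and a set $Z\subseteq\{0,1\}^W$ of size at least $\kappa^22^{m-1}$ such that $\PP[G_z(\zeta)=G_{z_0}(\zeta)]\ge\kappa^2/2$ for all $z\in Z$. Each such $G_z-G_{z_0}$ is affine-linear. By Fact \ref{fact:diss}, its coefficients have no dissociated subsequence longer than $O(\lambda^2)$, so it takes $2^{O(\lambda^3)}$ values on the cube. Define $Z'$ in the same way for $G'$.

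Since $|Z||Z'|>3^m$, two of the sums in $Z+Z'$ coincide. Thus there are $z_1,z_2\in Z$ and $z_1',z_2'\in Z'$ with $z_1-z_2=z_1'-z_2'\ne0$. The affine-linear polynomial
\[
(G_{z_1}-G_{z_2})-(G'_{z_1'}-G'_{z_2'})
\]
takes $2^{O(\lambda^3)}$ values. But its linear part is $(\partial_v\beta)(X)$, where $v=X(z_1-z_2)\notin V_\beta$. Applying \eqref{eq:spread} to the kernel of $\partial_v\beta$ shows that it takes at least $2^{\lambda^4-m}$ values. This is a contradiction.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:general}}]
Apply Lemma \ref{lem:fibres}. Let $z$ be the vector of all coefficients of $Q_0$ and the $P_\alpha$; its length is $n^{O(1)}$. Let $\mathcal M$ be the set of monomials of degree $d$ in $t_1,\dots,t_K$, omitting the squares if $d=2$. For a tuple $\ii$ and $\mu\in\mathcal M$, let $\tau_\mu$ be the coefficient of $\mu$ in $F(t_\ii)$. It is an integer linear form in $z$ with bounded coefficients.

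\emph{Reduction modulo $p$.} Let $C_1=C_1(d,K)$ be a large constant. Let $\mathcal N$ consist of those forms $\sum_{\mu\in\mathcal M}c_\mu\tau_\mu$ that are nonzero at $z$, over all $\ii\in\mathcal T$ and all integers $|c_\mu|\le n^{C_1}$. There are $n^{O(1)}$ of them. Apply Lemma \ref{lem:prime} with $C$ sufficiently large, and use bars for the resulting objects over $\FF_p$.

Write $\bar P_\alpha=\bar P_\alpha(0)+\bar P_\alpha^1+\bar P_\alpha^{\ge2}$, splitting by degree. For $x\in\{0,1\}^n$, the conditions $F(x)=0$ and $\deg(F_{N(x)}-Q_0)\le1$ are integer linear equations in $z$ with coefficients at most $n^d$. So whenever they hold for $z$, they hold for $\bar z$.

We apply Theorem \ref{thm:modp} to $\bar Q_0$, with $\Lambda=(N,(\bar P_\alpha^1)_{|\alpha|<d})$ and
\[
Y=\Big\{(\ell,y):\sum_\alpha\ell^\alpha\bar P_\alpha^{\ge2}=\bar Q_0\Big\},\qquad g(\ell,y)=-\sum_\alpha\ell^\alpha\big(\bar P_\alpha(0)+y_\alpha\big).
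\]
Here we set $y_\alpha=0$ when $|\alpha|=d$. By Lemma \ref{lem:fibres}, $\PP[F(\zeta)=0]$ exceeds the probability in Theorem \ref{thm:modp} by at most $1/n$.

Let $\ii$, $u=(\ell,y)$ and $q$ be given by that theorem, and let $Z\subseteq[B]^K$ be the set it counts. By the definitions of $Y$ and $g$, every $t\in Z$ is a zero of
\[
\bar\phi(t)=q(t)-\bar Q_0(t_\ii)+\sum_\alpha(\ell+N(t_\ii))^\alpha\big(y_\alpha+\bar P_\alpha(t_\ii)\big).
\]
This polynomial has degree at most $d$. The difference $q(t)-\bar Q_0(t_\ii)$ contains no monomial of $\mathcal M$. The last sum has the same degree-$d$ part as $\sum_\alpha N(t_\ii)^\alpha\bar P_\alpha(t_\ii)$. Hence each $\mu\in\mathcal M$ has coefficient $\bar\tau_\mu$ in $\bar\phi$.

\emph{Lifting to $\CC$.} It suffices to find a complex polynomial $\phi$ of degree at most $d$ that vanishes on $Z$ and has coefficient $\tau_\mu$ at each $\mu\in\mathcal M$. This is a linear system in the remaining coefficients. If it is inconsistent, there are numbers $(c_t)_{t\in Z}$ such that $c_\mu:=\sum_tc_t\mu(t)$ vanishes for every monomial $\mu\notin\mathcal M$ of degree at most $d$, while $\sum_{\mu\in\mathcal M}c_\mu\tau_\mu\ne0$.

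By Fact \ref{fact:cramer}, we may take the $c_t$ to be integers of size $B^{O_{d,K}(1)}$, with only $O_{d,K}(1)$ of them nonzero. Then $|c_\mu|\le n^{C_1}$, so the form $\sum_\mu c_\mu\tau_\mu$ belongs to $\mathcal N$. However, in $\FF_p$ we have $\sum_{\mu\in\mathcal M}c_\mu\bar\tau_\mu=\sum_tc_t\bar\phi(t)=0$. This contradicts Lemma \ref{lem:prime}.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

Call a matrix \emph{split} if it equals $uz^{\mathsf T}+zu^{\mathsf T}$ with $u$ rational and $z$ complex. Given a quadratic polynomial with coefficient matrix $A$, call a tuple $\ii$ a \emph{witness} if $A[\ii]$ agrees off the diagonal with no split matrix. The next lemma reduces the number of variables to $b$ while keeping many witnesses. Its proof uses a sampling argument of the kind used to test matrix rank \cite{KrS,JKSW}.

\begin{lemma}\label{lem:test}
Let $F$ satisfy the hypothesis of Theorem \ref{thm:main}, with $b$ sufficiently large. Then there are $K\in\{6,56\}$ and a quadratic polynomial $F'$ in $b$ variables with $\Omega(b^K)$ witness $K$-tuples, such that
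\[
\PP[F(\xi)=0]\le\PP[F'(\xi_1,\dots,\xi_b)=0]+e^{-\Omega(b)}.
\]
\end{lemma}
\begin{proof}
Let $A$ be the coefficient matrix of $F$. Only $2n+1$ monomials are not of the form $x_ix_j$ with $i<j$. So $A$ differs from every split matrix on at least $(b-3)n\ge bn/2$ pairs $i<j$. In particular, $n\ge2b-5$.

Let $S_1,S_2,\dots$ be independent random subsets of $[n]$, each containing every index independently with probability $1/b$. Let $\pi_r$ be the probability that there are distinct $i_j\in S_j$, for $j\le2r$, such that rows $i_1,\dots,i_r$ and columns $i_{r+1},\dots,i_{2r}$ of $A$ form a nonsingular matrix. Set $\pi_0=1$, and let $\eps>0$ be a small absolute constant.

\emph{Case 1: $\pi_3\ge\eps^3$.} Choose a uniformly random map $\gamma:[n]\to[b]$ and independent random signs $\sigma_i$. Let $F'(y_1,\dots,y_b)$ be obtained by substituting $x_i=\sigma_iy_{\gamma(i)}$. Let $\Phi$ be the proportion of $6$-tuples in $[b]$ whose first three and last three members index a nonsingular minor of the coefficient matrix of $F'$. Such tuples are witnesses, since split matrices have rank at most $2$.

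The set $\gamma^{-1}([6])$ stochastically dominates $S_1\cup\dots\cup S_6$. With probability at least $\eps^3$ it therefore contains indices $i_1,\dots,i_6$ as above. Given this set, these indices receive the labels $1,\dots,6$ in order with probability $6^{-6}$. In that case the minor for $(1,\dots,6)$ is a nonzero multilinear form in the six sign vectors $\sigma|_{\gamma^{-1}(j)}$. It is then nonzero with probability at least $2^{-6}$. By symmetry, $\EE\Phi\ge\delta:=12^{-6}\eps^3$.

Fix $\gamma$ with $\EE_\sigma\Phi\ge\delta$. Changing the signs in one fibre of $\gamma$ changes $\Phi$ by at most $6/b$. By the bounded differences inequality, $\Phi\ge\delta/2$ with probability $1-e^{-\Omega(b)}$. Since $\PP[F(\xi)=0]=\EE_\sigma\PP[F'(\xi_1,\dots,\xi_b)=0]$, some choice of $\sigma$ works.

\emph{Case 2: $\pi_3<\eps^3$.} Take the least $r\le2$ with $\pi_{r+1}<\eps^{r+1}$, so that $\pi_{r+1}<\eps\pi_r$. For a nonsingular $r\times r$ submatrix $A[P,P']$ with $P\cap P'=\emptyset$, let $\Gamma$ be the set of pairs $(i,j)$ of distinct indices outside $P\cup P'$ that extend it to a nonsingular submatrix. By averaging, we can fix $P,P'$ so that $S_1\times S_2$ meets $\Gamma$ with probability less than $\eps$.

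Let $U\subseteq[n]$ with $|U|\ge b$. The number of pairs of $\Gamma\cap U^2$ in $S_1\times S_2$ has mean $\mu=|\Gamma\cap U^2|/b^2$ and second moment at most $\mu(3|U|/b+\mu)$. The second moment method gives $\eps>\mu/(3|U|/b+\mu)$, so $|\Gamma\cap U^2|\le6\eps b|U|$.

The matrix $R_0=A[\cdot,P']A[P,P']^{-1}A[P,\cdot]$ agrees with $A$ at every pair of distinct indices outside $P\cup P'$ that is not in $\Gamma$. Hence the symmetric matrix $R=(R_0+R_0^{\mathsf T})/2$, of rank at most $4$, satisfies
\begin{equation}\label{eq:close}
\#\{i<j\text{ in }U:A_{ij}\ne R_{ij}\}\le7\eps b|U|\qquad\text{whenever }|U|\ge b.
\end{equation}
Taking $U=[n]$ shows that $R$ differs from every split matrix on at least $bn/4$ pairs. In particular, $R$ cannot be made split by deleting fewer than $b/4$ indices.

Write $x^{\mathsf T}Rx=\beta(\sum_ix_ia_i)$, with $a_i\in\CC^4$ and $\beta$ a quadratic form. Put $s=\lceil b/200\rceil$. By Fact \ref{fact:drop}, delete at most $16s$ indices so that the remaining $a_i$ contain $s$ disjoint bases of their span $V$. The form $\beta|_V$ is nonzero, and has at most two linear factors up to scaling.

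For each such factor $\lambda$, there are $s$ disjoint pairs of remaining indices $i,j$ with $\lambda(a_i),\lambda(a_j)$ linearly independent over $\QQ$. Otherwise, deleting fewer than $2s$ further indices would leave all $\lambda(a_i)$ in one $\QQ$-line, and would make $R$ split.

Let $U$ be a set of $b$ remaining indices containing these bases and pairs. Every proper subspace of $V$ misses at least $s$ of the $a_i$ with $i\in U$. Every $\QQ$-line misses at least $s$ of the $\lambda(a_i)$, for each factor $\lambda$. So, with probability at least $200^{-8}$, eight independent uniform indices from $U$ give vectors that span $V$ and include an independent pair for each factor.

Sample seven such blocks of eight indices. By \eqref{eq:close}, if $\eps$ is small enough, the following holds with probability $\Omega(1)$: all seven blocks have the property just described, the $56$ indices are distinct, and $A$ agrees with $R$ on all their pairs.

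Such a tuple $\ii$ is a witness. Indeed, suppose that $A[\ii]$ agrees off the diagonal with a split matrix $uz^{\mathsf T}+zu^{\mathsf T}$. Then $R[\ii]$ differs from this matrix by a diagonal matrix of rank at most $6$, so they agree entirely on one of the seven blocks. On that block, $\beta(\sum_jt_ja_{i_j})=2(u\cdot t)(z\cdot t)$. The block spans $V$, so by unique factorisation $u\cdot t$ is proportional to $\lambda(\sum_jt_ja_{i_j})$ for a linear factor $\lambda$ of $\beta|_V$. This contradicts the presence of an independent pair for $\lambda$.

Finally, obtain $F'$ by fixing the variables outside $U$ to signs that maximise the conditional probability of vanishing.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
We may assume that $b$ is large. Take $F'$ from Lemma \ref{lem:test}. Apply Theorem \ref{thm:general} to $F'(2x_1-1,\dots,2x_b-1)$, with $d=2$, $n=b$, and $\mathcal T$ the set of witnesses. The coefficient matrix of the resulting $\phi$ agrees off the diagonal with no split matrix. So the quadratic part of $\phi$ is nonzero and has no rational linear factor. Proposition \ref{prop:count}(1) gives
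\[
\PP[F(\xi)=0]\le e^{-\Omega(b)}+\frac{w^7}b+\frac{w^2}{B^2}\exp\Big(O\Big(\frac{\log b}{\log\log b}\Big)\Big).
\]
Since $w=\exp(\sqrt{\log b})$ and $B=\lfloor\sqrt b/w^4\rfloor$, this is the required bound.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:field}}]
Let $L$ be a rational linear form and $L'$ a complex one. Apply an $\FF$-linear projection $\pi:\CC\to\FF$, fixing $\FF$, to the coefficients of $F-LL'$. The result is $F-L\,\pi(L')$, and no zero coefficient becomes nonzero. Since $L\,\pi(L')$ is reducible over $\FF$, the hypothesis of Theorem \ref{thm:main} holds.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:higher}}]
We may assume that $b$ is large. The Chow rank assumption lets us write $F$ in the form \eqref{eq:form} with $k=dc$. Apply Fact \ref{fact:drop} with $s=\lfloor b/(2k^2)\rfloor$. After deleting at most $b/2$ indices, the remaining $a_i$ contain $s$ disjoint bases of their span $V$.

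Let $\tau$ be the restriction to $V$ of the degree-$d$ part of $f$. Let $G=\tau(\sum_ix_ia_i)$, where the sum is over the remaining indices. Since $d\ge3$, the polynomial $F-G$ has at most $(b/2+d)n^{d-1}<bn^{d-1}$ nonzero coefficients. Hence $G$ is irreducible, and so is $\tau$. In particular, $K=\dim V\ge3$.

Condition on all variables outside the $s$ bases, and pass to $\{0,1\}$-valued variables. We obtain a polynomial of the form \eqref{eq:form} in $Ks=\Theta(b)$ variables. Each proper subspace of $V$ misses at least $s$ of its vectors $a_i$, so at least $s^K$ tuples index bases of $V$. Apply Theorem \ref{thm:general} to these tuples. The top-degree part of the resulting $\phi$ is $2^d\tau(\sum_jt_ja_{i_j})$, which is irreducible. Since $w=b^{o(1)}$ and $B=b^{1/2-o(1)}$, Proposition \ref{prop:count}(2) gives the claimed bound, uniformly in the conditioning.
\end{proof}

\begin{example}\label{ex:sharp}
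Let $n=4s$. Let $R$ be the largest product of an initial segment of the primes congruent to $1$ modulo $4$ that is at most $s$. Consider
\[
F=(x_1+\dots+x_{2s})^2+(x_{2s+1}+\dots+x_{4s})^2-4R.
\]
There are $\exp(\Omega(\log n/\log\log n))$ integer solutions of $u^2+v^2=R$. For each of them, the two sums equal $2u$ and $2v$ with probability $\Omega(1/n)$. Thus $\PP[F(\xi)=0]\ge n^{-1}\exp(\Omega(\log n/\log\log n))$.

We check that $F$ is $\Omega(n)$-irreducible over $\RR$. As in the proof of Corollary \ref{cor:field}, it then also satisfies the hypothesis of Theorem \ref{thm:main} with $b=\Omega(n)$. If it were not, we could choose three indices from each half on which the coefficient matrix agrees off the diagonal with $uz^{\mathsf T}+zu^{\mathsf T}$, for real vectors $u,z$.

Equip $\RR^2$ with the indefinite form $\langle(a,c),(a',c')\rangle=ac'+a'c$. The six vectors $(u_i,z_i)$ have pairwise products $2$ within each triple and $0$ between the triples. Orthogonality puts each triple on a line. The equal products then force its three vectors to coincide, with square $2$. This gives two orthogonal vectors of positive square, which is impossible for this form.
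\end{example}

\section{Concluding remarks}

The bound \eqref{eq:conj} remains open for general polynomials of degree $d\ge3$. The subtraction argument in Step 3 of Section \ref{sec:quad} makes little use of the degree. The main missing ingredient is an analogue of Lemma \ref{lem:structure} for tensors, with Schmidt rank in place of matrix rank. Such a lemma would have to include a version of the principle that biased polynomials have low rank, with polynomial bounds and for variables restricted to $\{0,1\}$.

For $d=3$, the exponent in Theorem \ref{thm:higher} is inherited from Theorem \ref{thm:sal}. A uniform affine dimension growth bound for cubics would raise it to $1$, with no other change to the proof. Huang and Liu \cite{HL} recently announced the uniform bound for projective cubics, but our argument needs the affine statement.

Finally, the polynomial in Example \ref{ex:sharp} is close to one that factors over $\CC$. For quadratics that are $b$-irreducible over $\CC$, the correct bound may be $b^{-1}(\log b)^{O(1)}$. Proving this by our method would require improving both the factor $w^{O(1)}$ and Proposition \ref{prop:count}(1).

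\end{document}
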